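\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\MCF}{MCF}
\DeclareMathOperator{\PF}{PF}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\HB}{\overline{\mathbb H}}
\newcommand{\mc}{\mathcal}
\newcommand{\sm}{\smallsetminus}

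\begin{document}

\title[Period functions for hyperbolic $3$-orbifolds]{Period functions and transfer operators for hyperbolic $3$-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every lattice $\Gamma$ of isometries of hyperbolic $3$-space, in particular for every Bianchi group, we construct finite-term transfer operators on the sphere at infinity whose regular $1$-eigenfunctions correspond bijectively to the Maass cusp forms for $\Gamma$. This covers every Laplace eigenvalue of $\Gamma$ other than $1$. Up to finitely many small eigenvalues, the same holds in all dimensions for lattices with enough convex cocompact subgroups of codimension one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice, uniform or not, in the isometry group of hyperbolic $3$-space. We show that the Maass cusp forms for $\Gamma$ can be identified with the solutions of a finite system of finite-term functional equations on open subsets of the sphere at infinity. This system is the eigenvalue equation of a transfer operator.

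The model for such a statement is the modular group. Mayer \cite{Mayer} expressed its Selberg zeta function through Fredholm determinants of the operator
\[
 f\longmapsto \sum_{n\ge 1}(z+n)^{-2s}f\Big(\frac1{z+n}\Big).
\]
By Lewis and Zagier \cite{LZ} and Chang and Mayer \cite{CM}, the eigenfunctions of this operator with eigenvalue $\pm1$ give the Maass cusp forms themselves. The link consists of the \emph{period functions}, which are solutions of
\[
 \psi(x)=\psi(x+1)+(x+1)^{-2s}\psi\Big(\frac{x}{x+1}\Big).
\]
Pohl \cite{Pohl}, following \cite{MP}, extended the correspondence to a large class of nonuniform Fuchsian lattices by means of finite-term transfer operators. The key idea of \cite{Pohl} is to read the eigenvalue equation as an additivity law. It says that the period attached to a boundary interval is the sum of the periods attached to the pieces of that interval. The components of an eigenfunction therefore glue to a parabolic cocycle, and \cite{BLZ} turns the cocycle into a cusp form. Later work treats Hecke triangle groups of infinite covolume \cite{BP} and vector-valued forms of real weight \cite{BCP}. For compact surfaces see \cite{Poll91,LT}.

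All these results rest on Fuchsian groups, a limitation noted in the survey \cite{Hilgert}. In higher dimensions, transfer operators have been used to continue zeta functions \cite{Fried,Poll94}, and on compact manifolds Laplace eigenfunctions correspond to resonant states of the geodesic flow \cite{DFG}. Closest to our subject are the cohomological interpretations by Bunke and Olbrich \cite{BO95} for uniform lattices and by Bruggeman, Choie, Miatello and Pohl \cite{BCMP} for torsion-free nonuniform lattices of rank one. In dimension three, the latter attaches to a cusp form a class of $2$-cocycles modulo coboundaries. It does not involve a transfer operator. To our knowledge, no analogue of the theorem of \cite{Pohl} was known for any lattice in dimension three or higher.

We work in dimension $d+1$, under a Condition~\eqref{W} stated in Section~\ref{sec:W}. In Section~\ref{sec:prelim} we construct a transfer operator $\mc L_s$. It is finite-term if $\Gamma$ is uniform. Otherwise it contains series over the cusp stabilizers, as Mayer's operator does, and it has a finite-term companion $\mc L_s^{\mathrm{fin}}$. The matrix entries of these operators are combinations of weighted composition operators $\varphi\mapsto|\gamma'|^s\,\varphi\circ\gamma$ with $\gamma\in\Gamma$. Unlike in \cite{Pohl}, both signs occur.

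\begin{thmA}
Let $\Gamma$ be a lattice of isometries of hyperbolic $(d+1)$-space. If $d\ge3$, assume \eqref{W}. There is a finite set $\mc E\subset[\frac d2,d)$ such that the following holds whenever $\Rea s\ge \frac d2$ and $s\notin\mc E$.
\begin{enumerate}[{\rm(i)}]
\item The space of square-integrable Laplace eigenfunctions for $\Gamma$ with eigenvalue $s(d-s)$ is isomorphic to the space of real-analytic $1$-eigenfunctions of $\mc L_s$.
\item Its subspace of Maass cusp forms is isomorphic to the space of those real-analytic $1$-eigenfunctions of $\mc L_s^{\mathrm{fin}}$ which decay at the cusps.
\end{enumerate}
For $d=2$ the construction can be arranged so that no eigenvalue of $\Gamma$ other than $1$ has its parameter in $\mc E$, and so that $\mc E=\{1\}$ if $\Gamma$ is a Bianchi group.
\end{thmA}

In particular all eigenvalues greater than $d^2/4$ are covered. The eigenvalue $d^2/4$ is not, see Remark~\ref{rem:final}. Condition~\eqref{W} holds for the uniform arithmetic lattices of simplest type in every dimension.

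The proof follows the idea of \cite{Pohl}: we show that an eigenfunction of $\mc L_s$ is an additive function of boundary regions. In dimension two this point of view also appears in \cite{Br,Manin}. The new difficulty is that regions on a sphere meet along curves, and these curves carry dynamics and spectrum of their own. We therefore cut the sphere only along limit sets of convex cocompact subgroups. In dimension three there are enough of these by \cite{KM,CF,KW}. We define $\mc L_s$ by inclusion and exclusion over families of pairwise crossing limit sets, in the manner of the M\"obius function of Cartier and Foata \cite{CaF}. The failure of additivity across one limit set then satisfies an equation of the same shape for its stabilizer. This stabilizer has infinite covolume, and scattering theory shows that the equation has no nonzero solution.

Section~\ref{sec:prelim} contains the constructions, illustrated by the right-angled dodecahedron. Parts (i) and (ii) of Theorem~A are proved in Section~\ref{sec:isom}. Section~\ref{sec:choices} discusses the dependence on choices and proves the last assertion.

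\section{Walls, transfer operators, and period functions}\label{sec:prelim}

We realize hyperbolic space $\HH$ of dimension $d+1\ge2$ as the unit ball, with boundary $S$ and closure $\HB$. Diameters are Euclidean. The lattice $\Gamma$ may have torsion and may reverse orientation. Throughout,
\[
 \Rea s\ge \tfrac d2,\qquad s\neq \tfrac d2,\qquad \lambda=s(d-s).
\]
An \emph{eigenfunction} on an open subset of $\HH$ is a solution of $\Delta v=\lambda v$, where $\Delta\ge0$ is the Laplacian.

We use the \emph{convergence property} of discrete groups. Any sequence of distinct elements of $\Gamma$ has a subsequence $(\gamma_j)$ for which there are $\xi,\eta\in S$ with
\begin{equation}\label{conv}
 \gamma_j\to\xi\ \text{ on $\HB\sm\{\eta\}$},\qquad \gamma_j^{-1}\to\eta\ \text{ on $\HB\sm\{\xi\}$},
\end{equation}
both locally uniformly. Since $\Gamma$ is a lattice, each $\eta\in S$ is cuspidal or \emph{conical}. The latter means that $\eta$ occurs in \eqref{conv} for a sequence such that $\gamma_j\eta$ has a limit different from $\xi$.

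For a cuspidal point $q$ we use upper half-space coordinates $(z,t)\in\R^d\times\R_{>0}$ with $q=\infty$. The translations in $\Gamma$ form a lattice $L_q\subset\R^d$. A $\Gamma$-invariant eigenfunction of polynomial growth satisfies
\[
 u(z,t)=a_qt^s+b_qt^{d-s}+O(e^{-\varepsilon t})\qquad(t\to\infty).
\]
Let $E_s(\Gamma)$ be the space of such $u$ with all $a_q=0$. It is the $\lambda$-eigenspace in $L^2(\Gamma\backslash\HH)$. For $\Rea s>d/2$ this is clear. For $\Rea s=d/2$, Green's identity on the truncated quotient shows that a positive combination of the $|b_q|^2$ vanishes, so that all $b_q=0$. The space $\MCF_s(\Gamma)$ of \emph{Maass cusp forms} consists of the $u\in E_s(\Gamma)$ with all $b_q=0$. For uniform $\Gamma$ it equals $E_s(\Gamma)$.

\subsection{The condition on $\Gamma$}\label{sec:W}

A \emph{wall} is a topological $(d-1)$-sphere $h\subset S$ whose stabilizer in $\Gamma$ acts cocompactly on the convex hull $C_h\subset\HH$ of $h$. By the Jordan--Brouwer theorem, $S\sm h$ has two components, each with boundary $h$. We call them the \emph{sides} of $h$, and we write $H^*$ for the side opposite to $H$. Our condition is:
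\begin{equation}\label{W}\tag{W}
 \text{Any two distinct points of $S$ lie in opposite sides of some wall.}
\end{equation}

\begin{example}\label{ex:W}
\begin{enumerate}[(a)]
\item For $d=1$, Condition~\eqref{W} holds because the pairs of fixed points of hyperbolic elements are dense in $S\times S$.
\item For $d=2$, Condition~\eqref{W} holds for every lattice. We may pass to a torsion-free subgroup of finite index in $\PSL_2(\C)$. Given $K>1$ and two disjoint round circles, there is then a $K$-quasi-Fuchsian closed surface subgroup whose limit set separates the two circles. This is due to Kahn and Markovic \cite{KM} in the uniform case and to Kahn and Wright \cite[Theorem~1.1]{KW} otherwise. See also \cite[Theorem~1.1]{CF}.
\item For a Bianchi group $\PSL_2(\mc O_k)$, round walls suffice. If $N\in\N$ is not a norm from $k$, then the Hermitian form $|z_1|^2-N|z_2|^2$ is anisotropic over $k$, so the circle $|z|^2=N$ is a wall. So are its images under $\PGL_2(k)$, and they are dense among all circles.
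\item For a uniform arithmetic lattice of simplest type, the boundaries of the rational hyperplanes are walls, and they are dense among all round spheres of codimension one.
\end{enumerate}
\end{example}

Assume \eqref{W} from now on. Every geodesic leaves the cusp regions, so it has a $\Gamma$-translate which meets a fixed compact subset of $\HH$. The pairs of endpoints of the geodesics meeting this subset form a compact set, and separation by a given wall is an open condition. Hence finitely many $\Gamma$-orbits of walls already separate all pairs of points. We fix such a union $\mc W$ of orbits. From now on a wall is an element of $\mc W$.

The union of the hulls $C_h$ is compact modulo $\Gamma$. In particular no wall contains a cuspidal point. By cocompactness of the stabilizers, only finitely many $C_h$ meet a given compact set. So only finitely many walls exceed a given diameter. If a wall lies in a small cap, then one of its sides lies in that cap. Thus:
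\begin{equation}\label{null}
 \text{For each $\varepsilon>0$, all but finitely many walls have a side of diameter $<\varepsilon$.}
\end{equation}

Two walls \emph{cross} if each side of one meets each side of the other. For sides $H,K$, the relation $H\cap K=\emptyset$ is equivalent to $H\subset K^*$. For a finite set $\tau$ of walls put $\Lambda_\tau=\bigcap_{h\in\tau}h$, and let $\Gamma_\tau$ be the group of those $\gamma\in\Gamma$ which preserve each side of each $h\in\tau$. In particular $\Lambda_\emptyset=S$ and $\Gamma_\emptyset=\Gamma$.

\subsection{Discretization}

We use Sageev's cube complex dual to $\mc W$ \cite{Sageev}. Its cocompactness is known \cite{BW,EG}. We need a description in terms of $S$ and therefore give direct proofs.

A \emph{vertex} $x$ is a choice of a side $h_x$ of every wall $h$ such that any two chosen sides meet and $\inf_h\diam h_x>0$. We call $h^x=(h_x)^*$ the \emph{rejected} side. The group $\Gamma$ acts on the vertices.

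Vertices exist. Indeed, let $\mu$ be the surface measure and choose $h_x$ with $\mu(h_x)\ge\mu(h^x)$. The diameters are then bounded below. If $h_x\cap k_x=\emptyset$, then $k^x$ contains $h_x$ and also the nonempty open set $h^x\cap k^x$. This gives $\mu(h_x)<\mu(k_x)$, and by symmetry the opposite inequality, which is absurd.

Each cuspidal point $q$ defines a vertex $x_q$ which chooses the sides containing $q$. To see this, note that the hulls $C_h$ avoid a horoball at $q=\infty$. So the rejected sides have uniformly bounded diameter in $\R^d$, and each chosen side contains one of two fixed points of $\R^d$.

By \eqref{null}, only finitely many sides rejected by $x$ exceed a given diameter, and the set
\[
 \Sep(x,y)=\{h\mid h_x\ne h_y\}
\]
is finite for any two vertices. In particular each rejected side lies in a maximal one. A wall $h$ is \emph{adjacent} to $x$ if $h^x$ is maximal among the sides rejected by $x$. Equivalently, $h^x$ meets $k_x$ for all $k\ne h$. Hence two distinct adjacent walls $h,k$ cross if and only if $h^x\cap k^x\neq\emptyset$.

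A \emph{cube at $x$} is a finite, possibly empty, set $\sigma$ of pairwise crossing walls adjacent to $x$. Reversing the choices of $x$ on $\sigma$ gives a vertex $\sigma x$. We write $hx$ for $\{h\}x$. For disjoint cubes $\sigma,\tau$ at $x$ and a vertex $y$ we set
\begin{align*}
 D(x,\tau)&=\textstyle\bigcup_{h\in\tau}h^x,\\
 \sigma*\tau&=\sigma\cup\{k\in\tau\mid \text{$k$ crosses every $h\in\sigma$}\},\\
 m(x,y)&=\{h\in\Sep(x,y)\mid\text{$h$ is adjacent to $x$}\}.
\end{align*}

\begin{lem}\label{lem:comb}
Let $x,y$ be vertices and let $\sigma,\tau$ be disjoint cubes at $x$.
\begin{enumerate}[{\rm(i)}]
\item The set $m(x,y)$ is a cube at $x$. It is nonempty if $x\ne y$.
\item If $m(x,y)=\tau$, then $\Sep(\sigma x,y)=\sigma\sqcup\Sep(x,y)$ and $m(\sigma x,y)=\sigma*\tau$.
\item The set $\sigma*\tau$ is a cube at $\sigma x$, and $D(x,\tau)\subset D(\sigma x,\sigma*\tau)$.
\item Suppose that $\tau$ is also a cube at $y$ and that $k_x=k_y$ for $k\in\tau$. Then $y$ is reached from $x$ by finitely many steps $x'\mapsto hx'$, where $h\notin\tau$ and $\tau\cup\{h\}$ is a cube at $x'$.
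\end{enumerate}
\end{lem}

\begin{proof}
(i) If $h\in\Sep(x,y)$ and $h^x\subset k^x$, then $k_x$ misses $h_y$, so $k\in\Sep(x,y)$. Thus $m(x,y)$ corresponds to the maximal sides among those rejected by $x$ and chosen by $y$. These sides meet pairwise.

(ii) The first claim holds because $\sigma\cap\Sep(x,y)=\sigma\cap\tau=\emptyset$. The sides rejected by $\sigma x$ and chosen by $y$ are the $h_x$ with $h\in\sigma$ and the $k^x$ with $k\in\Sep(x,y)$. Each such $h_x$ is maximal among them, since it meets every $k_x$ and $h$ crosses the other walls in $\sigma$. The side $k^x$ is maximal if and only if $k\in\tau$ and $k^x\not\subset h_x$ for all $h\in\sigma$. The last condition says that $k$ crosses all $h\in\sigma$.

(iii) For the first claim apply (ii) and (i) with $y=\tau x$. If $k\in\tau$ does not cross some $h\in\sigma$, then $k^x\subset h_x=h^{\sigma x}$. This gives the second claim.

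(iv) Let $x\ne y$ and $h\in m(x,y)$. Then $h\notin\tau$. If $h$ did not cross some $k\in\tau$, then $k^y=k^x\subset h_x=h^y$, although $k$ is adjacent to $y$. So $\tau\cup\{h\}$ is a cube at $x$, and by (iii) also at $hx$. Now use induction on $|\Sep(x,y)|$.
\end{proof}

\begin{lem}\label{lem:cover}
Let $x$ be a vertex, and consider the sides $h^x$ with $h$ adjacent to $x$. If $x=x_q$, they cover $\R^d=S\sm\{q\}$ and form finitely many $L_q$-orbits. If $x$ is not of the form $x_q$, they cover $S$ and are finite in number.
\end{lem}

\begin{proof}
By \eqref{W}, at most one point $\eta$ lies in no rejected side. Suppose that such a point is conical. Take a sequence as in \eqref{conv} and a side $H$ with $\lim\gamma_j\eta\in H$ and $\xi\in H^*$. For large $j$ the side $\gamma_j^{-1}H$ contains $\eta$. Its diameter tends to $0$, so it is rejected, a contradiction. Hence $\eta$ is cuspidal. It then lies in all chosen sides, and $x=x_\eta$.

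If $x$ is not of the form $x_q$, take a finite cover of $S$ by rejected sides. A maximal rejected side either belongs to this cover or has diameter at least its Lebesgue number. There are finitely many such sides. For $x_q$ argue in the same way with a cover of $\R^d$ by finitely many $L_q$-orbits of rejected sides, and count the maximal sides which meet a compact fundamental domain for $L_q$.
\end{proof}

A \emph{state} is a pair $\alpha=(x,\tau)$ where $\tau$ is a nonempty cube at $x$. We write $D_\alpha=D(x,\tau)$. By Lemma~\ref{lem:cover}, a wall adjacent to $x$ belongs to only finitely many cubes at $x$. Moreover, the nonempty cubes at $x_q$ form finitely many free $L_q$-orbits.

\begin{example}\label{ex:dod}
Let $\Gamma$ be generated by the reflections in the faces of a compact right-angled dodecahedron, and let $\mc W$ consist of the boundary circles of all mirrors. The dual cube complex is the Davis complex. Its vertices are the tiles, and the walls adjacent to a tile are those of its faces. Modulo $\Gamma$ there are $62$ states, one for each face, edge and corner of the dodecahedron. Each $D_\alpha$ is a union of one, two or three mutually orthogonal discs.
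\end{example}

\subsection{Finiteness and contraction}

\begin{lem}\label{lem:finite}
There are finitely many $\Gamma$-orbits of states, and each state has finite stabilizer.
\end{lem}

\begin{proof}
It suffices to treat the states $(x,\{h\})$. Consider the convex hulls in $\HH$ of the closures of $h^x$ and of all $k_x$. Any two of them meet, and their distances from the origin $o$ are bounded. Pick one, $Q_0$, whose distance from $o$ is within $1$ of the supremum, and let $p$ be its point nearest to $o$.

Let $Q$ be any of the hulls, $p'$ its point nearest to $o$, and $p''\in Q\cap Q_0$. By thinness of triangles, the segment $[o,p'']$ passes within a universal distance $c_0$ of $p$ and of $p'$. After passing $p'$ it stays within $c_0$ of $Q$. Since $\dist(o,p')\le\dist(o,p)+1$, we get $\dist(p,Q)\le1+4c_0$.

Seen from $p$, the side $h^x$ and all sides $k_x$ therefore have diameter bounded below by a universal constant. This includes both sides of $h$, so $\dist(p,C_h)$ is universally bounded. After applying an element of $\Gamma$, the point $p$ lies in a fixed compact set. Then $h^x$ and all $k_x$ have diameter at least some $\varepsilon$ depending only on $\Gamma$ and $\mc W$. By \eqref{null} this leaves finitely many possibilities for $(x,h)$.

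Suppose that infinitely many elements fix $x$ and $h$, and pass to a sequence as in \eqref{conv}. They preserve $C_h$, so $\eta\in h$ and $\eta$ is not cuspidal. By Lemma~\ref{lem:cover}, $\eta\in k^x$ for some $k$. Then $\diam\gamma_jk_x\to0$, although $x$ chooses $\gamma_jk_x$. This is a contradiction.
\end{proof}

The \emph{successors} of a state $(x,\tau)$ are the states $(\sigma x,\sigma*\tau)$, where $\sigma$ is a nonempty cube at $x$ disjoint from $\tau$. Iterated successors are called \emph{descendants}. By Lemma~\ref{lem:comb}(ii), a descendant $(x',\tau')$ of generation $N$ satisfies
\begin{equation}\label{desc}
 m(x',\tau x)=\tau',\qquad\tau\subset\Sep(x',\tau x),\qquad|\Sep(x',\tau x)|>N.
\end{equation}
In particular, a given state occurs in only finitely many generations.

\begin{lem}\label{lem:contr}
Let $\alpha=(x,\tau)$ be a state.
\begin{enumerate}[{\rm(i)}]
\item For each state $\beta$ let $U_\beta\subset\HB$ be open, with $D_\beta\subset U_\beta$ and $U_{\gamma\beta}=\gamma U_\beta$ for $\gamma\in\Gamma$. Then each compact subset of $\HH\cup D_\alpha$ lies in $U_\beta$ for all but finitely many descendants $\beta$ of $\alpha$.
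\item Let $\kappa\subset\tau$ and $\zeta\in S\sm\Lambda_\kappa$. Then $\zeta\in D(x',\tau'\sm\kappa)$ for all but finitely many descendants $(x',\tau')$ of $\alpha$ with $\kappa\subset\tau'$.
\end{enumerate}
\end{lem}

\begin{proof}
If either claim fails, Lemma~\ref{lem:finite} gives a state $\beta=(x',\tau')$ and a sequence as in \eqref{conv} such that all $\gamma_j^{-1}\beta$ are exceptions. We use the following observation. If $\xi$ lies in a side $H$ and $y$ is any vertex, then $\gamma_jy$ chooses $H$ for large $j$, because $\diam\gamma_j^{-1}H^*\to0$. The same holds for $\eta$ and $\gamma_j^{-1}$.

By \eqref{desc}, the vertices $\gamma_j^{-1}x'$ choose $h_x$ for all $h\in\tau$. Hence $\eta\notin D_\alpha$.

Put $y=\tau x$. By \eqref{desc}, $m(x',\gamma_jy)=\tau'$. For $h\in\tau'$ the vertices $\gamma_jy$ choose $h^{x'}$, so $\xi\notin h_{x'}$. Thus it is not the case that $\xi$ is cuspidal and $x'=x_\xi$. By Lemma~\ref{lem:cover}, $\xi\in k^{x'}$ for some $k$ adjacent to $x'$. The observation gives $k\in m(x',\gamma_jy)=\tau'$. Hence $\xi\in D_\beta$.

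For large $j$, the element $\gamma_j$ therefore maps a given compact subset of $\HH\cup D_\alpha$ into $U_\beta$. This proves (i).

In (ii) we may assume that for each $h\in\kappa$ the wall $h'=\gamma_jh\in\tau'$ does not depend on $j$. From $\gamma_jC_h=C_{h'}$ we get $\eta\in h$ and $\xi\in h'$. So $\zeta\ne\eta$ and $\xi\in D(x',\tau'\sm\gamma_j\kappa)$. Then $\gamma_j\zeta$ lies in this open set for large $j$, a contradiction.
\end{proof}

\subsection{The family of transfer operators}\label{sec:TO}

For a function $\varphi$ on an open subset of $S$ and $\gamma\in\Gamma$ let
\[
 \big(\pi_s(\gamma^{-1})\varphi\big)(\xi)=|\gamma'(\xi)|^s\,\varphi(\gamma\xi),
\]
where $|\gamma'|$ is the conformal factor. The same rule is used for passing to half-space coordinates. Let $\mc F_s$ be the space of families $f=(f(\alpha))_\alpha$, indexed by the states, such that
\[
 f(\alpha)\in C^\omega(D_\alpha;\C)\qquad\text{and}\qquad f(\gamma\alpha)=\pi_s(\gamma)f(\alpha).
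\]
By Lemma~\ref{lem:finite}, such a family is determined by finitely many components. We define the \emph{transfer operator} on $\mc F_s$ by
\begin{equation}\label{TO}
 (\mc L_sf)(x,\tau)=\sum_{\sigma}(-1)^{|\sigma|-1}f(\sigma x,\sigma*\tau)\qquad\text{on $D(x,\tau)$},
\end{equation}
where $\sigma$ runs through the nonempty cubes at $x$ disjoint from $\tau$. Each term is defined on $D(x,\tau)$ by Lemma~\ref{lem:comb}(iii). The sum is finite unless $x=x_q$.

\begin{example}
In Example~\ref{ex:dod}, let $r_\sigma$ be the product of the commuting reflections in the walls of $\sigma$. The equation $f=\mc L_sf$ is the system of $62$ equations
\[
 f_\tau(\xi)=\sum_{\sigma\ne\emptyset,\ \sigma\cap\tau=\emptyset}(-1)^{|\sigma|-1}\,|r_\sigma'(\xi)|^s\,f_{\sigma*\tau}(r_\sigma\xi),\qquad\xi\in D_\tau .
\]
For $s=2$, inclusion and exclusion shows that $f_\tau(\xi)=\int_{S\sm D_\tau}|\xi-\eta|^{-4}\,d\eta$ is a solution.
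\end{example}

At $x_q$ we regularize the series with the next lemma. The variable $t$ is included for later use. Let $V_d$ be the volume of the unit sphere in $\R^d$, and put
\[
 A=\frac{V_d}{(d-2s)\covol L_q},\qquad B_q=\frac{V_d\,\mathrm B(\frac d2,s-\frac d2)}{2\covol L_q}\neq0,
\]
where $\mathrm B$ is Euler's beta function.

\begin{lem}\label{lem:sum}
Let $g$ be real-analytic near $0\in\R^{d+1}$ and $c=g(0)$. For large $|z|^2+t^2$ let
\[
 w(z,t)=\frac{t^s}{(|z|^2+t^2)^{s}}\;g\Big(\frac{(z,t)}{|z|^2+t^2}\Big).
\]
\begin{enumerate}[{\rm(i)}]
\item On each bounded open subset of $\C^{d+1}$, for sufficiently large $R_0$, the functions
\[
 \sum_{\omega\in L_q,\ R_0<|\omega|\le R}t^{-s}w(z+\omega,t)-cAR^{d-2s}
\]
are holomorphic and converge uniformly as $R\to\infty$.
\item As $t\to\infty$,
\[
 \lim_{R\to\infty}\Big(\sum_{|\omega|\le R}w(z+\omega,t)-cAR^{d-2s}t^s\Big)=cB_qt^{d-s}+O(t^{d-\Rea s-1}).
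\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Each term equals $c|\omega|^{-2s}+O(|\omega|^{-d-1})$. By partial summation, the expression $\sum_{0<|\omega|\le R}|\omega|^{-2s}-AR^{d-2s}$ converges.

(ii) Shifting the center of the ball $|\omega|\le R$ changes $O(R^{d-1})$ terms of size $O(R^{-d})$. So the limit is $L_q$-periodic, and we may take $z$ in a bounded fundamental domain $P$. Then $w(z+\omega,t)$ differs from the mean of $ct^s(|\cdot|^2+t^2)^{-s}$ over $\omega+P$ by $O\big(t^{\Rea s}(|\omega|^2+t^2)^{-\Rea s-1/2}\big)$. These errors add up to $O(t^{d-\Rea s-1})$. Finally,
\[
 \frac1{\covol L_q}\int_{|z|\le R}\frac{t^s\,dz}{(|z|^2+t^2)^s}-AR^{d-2s}t^s\longrightarrow B_qt^{d-s}.
\]
This is the beta integral for $\Rea s>d/2$, and it extends by analytic continuation.
\end{proof}

We denote the limit in (ii) by $\sum^*_\omega w(z+\omega,t)$, and we use the same notation for the boundary values $t^{-s}w|_{t=0}$. It is the ordinary sum if $\Rea s>d/2$ or $c=0$.

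Let $\Sigma_q$ be a set of representatives for the nonempty cubes at $x=x_q$ modulo $L_q$. Since $q\in D(\sigma x,\sigma)$, the function
\begin{equation}\label{phiq}
 \varphi_q=\sum_{\sigma\in\Sigma_q}(-1)^{|\sigma|-1}f(\sigma x,\sigma)
\end{equation}
has the form $|z|^{-2s}g(z/|z|^2)$ for large $|z|$, with $g$ real-analytic near $0$. We put
\[
 c_q(f)=g(0).
\]
Up to finitely many terms, the series \eqref{TO} at $x_q$ is $\sum_{\omega\in L_q}\varphi_q(z+\omega)$, and we interpret it as $\sum^*$. The result is real-analytic. As in the proof of (ii), it does not depend on $\Sigma_q$ or on the origin. It is also unchanged by rotating or rescaling the coordinates. Hence $\mc L_s$ maps $\mc F_s$ to itself.

\subsection{Period functions}\label{sec:PF}

We define the spaces of \emph{period functions} and of \emph{cuspidal period functions} by
\begin{align*}
 \PF_s(\Gamma;\mc W)&=\{f\in\mc F_s\mid\mc L_sf=f\},\\
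 \PF^0_s(\Gamma;\mc W)&=\{f\in\PF_s(\Gamma;\mc W)\mid c_q(f)=0\text{ for all cuspidal $q$}\}.
\end{align*}

We now describe the second space by finite-term equations. Choose representatives $\alpha$ for the orbits of states, and express all components of $f$ through the finitely many $f_\alpha=f(\alpha)$.

For a representative $\alpha=(x_q,\tau)$, fix a basis of $L_q$ and a sufficiently large finite coordinate box $\Pi\subset L_q$. Then on $D_\alpha$
\[
 (\mc L_sf)(\alpha)=M_\alpha f+\sideset{}{^*}\sum_{\omega\notin\Pi}\varphi_q(\,\cdot+\omega),
\]
where $M_\alpha f$ is a finite sum. The set $L_q\sm\Pi$ is a finite disjoint union of sets
\[
 Q=\omega_Q+\N_0e_1+\dots+\N_0e_k,
\]
where $1\le k\le d$ and the $e_i$ are, up to sign, distinct basis vectors depending on $Q$. For each $Q$ we add a component $F_{\alpha,Q}$, defined on $D_\alpha+Q$. We replace the equation for $f_\alpha$ by
\begin{align}
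 f_\alpha&=M_\alpha f+\sum_QF_{\alpha,Q}(\,\cdot+\omega_Q),\label{fin1}\\
 F_{\alpha,Q}&=\varphi_q+\sum_{\emptyset\ne I\subset\{1,\dots,k\}}(-1)^{|I|-1}F_{\alpha,Q}\Big(\,\cdot+\sum_{i\in I}e_i\Big).\label{fin2}
\end{align}
For the other representatives we keep \eqref{TO}. Finally, we average the right-hand side of the equation for each $f_\alpha$ over the finite stabilizer of $\alpha$. This last step is void if $\Gamma$ is torsion-free.

The right-hand sides define the finite-term operator $\mc L_s^{\mathrm{fin}}$ on vectors $(f,F)$. Such a vector \emph{decays at the cusps} if all $c_q(f)$ vanish and all $F_{\alpha,Q}(z)$ tend to $0$ as $|z|\to\infty$.

\begin{prop}\label{prop:fin}
The map $(f,F)\mapsto f$ is an isomorphism from the space of real-analytic $1$-eigenfunctions of $\mc L_s^{\mathrm{fin}}$ which decay at the cusps onto $\PF^0_s(\Gamma;\mc W)$.
\end{prop}

\begin{proof}
The averaging makes each $f_\alpha$ invariant under its stabilizer, so $f$ defines an element of $\mc F_s$. If $c_q(f)=0$, then $\varphi_q(z)=O(|z|^{-d-1})$. So the series
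\[
 \sum_{n\in\N_0^k}\varphi_q(z+n_1e_1+\dots+n_ke_k)
\]
defines a real-analytic solution of \eqref{fin2} which tends to $0$ at infinity. It is the only such solution. Indeed, for any solution of \eqref{fin2} the partial sum over $n\in\{0,\dots,N-1\}^k$ telescopes to $\sum_I(-1)^{|I|}F_{\alpha,Q}(z+N\sum_{i\in I}e_i)$, and decay makes this tend to $F_{\alpha,Q}(z)$. With these $F_{\alpha,Q}$, the right-hand side of \eqref{fin1} equals $(\mc L_sf)(\alpha)$, which averaging does not change.
\end{proof}

\subsection{Outgoing eigenfunctions}\label{sec:out}

Let $\rho(p)=1-|p|^2$. An eigenfunction $v$ is \emph{outgoing} on an open set $D\subset S$ if $\rho^{-s}v$ extends real-analytically across $D$. The restriction of $\rho^{-s}v$ to $D$ is its \emph{boundary value}. Replacing $v$ by $v\circ\gamma^{-1}$ applies $\pi_s(\gamma)$ to the boundary value. These are the analytic boundary germs of \cite{BLZ,BCMP}, where part (i) of the next lemma can be found.

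\begin{lem}\label{lem:germ}
\begin{enumerate}[{\rm(i)}]
\item Each $\varphi\in C^\omega(D)$ is the boundary value of an outgoing eigenfunction defined near $D$. An eigenfunction on a connected domain vanishes if it is outgoing with boundary value $0$ on a nonempty open set.
\item If $v$ is an eigenfunction and $\rho^{-s}v$ is smooth up to $D$, then $v$ is outgoing on $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) In half-space coordinates, with $\nabla^2=\sum\partial_{z_i}^2$, we have
\begin{equation}\label{indicial}
 (\Delta-\lambda)\big(t^{s+j}a(z)\big)=-j(2s-d+j)\,t^{s+j}a-t^{s+j+2}\,\nabla^2a.
\end{equation}
The factor $j(2s-d+j)$ is nonzero for $j\ge1$. So the only formal solution with boundary value $\varphi$ is
\begin{equation}\label{series}
 t^s\sum_{j\ge0}\frac{(-t^2/4)^j}{j!\,(s-\frac d2+1)_j}\,\nabla^{2j}\varphi(z).
\end{equation}
By Cauchy's estimates it converges for small $t$, locally uniformly for complex $z$ near $D$. The local solutions patch by uniqueness.

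(ii) Let $\xi\in D$, and let $\chi\in C^\infty(\HB)$ have small support and equal $1$ near $\xi$. Then $e=(\Delta-\lambda)(\chi v)$ lies in $\rho^{s+1}C^\infty(\HB)$ and vanishes near $\xi$. The Green function of $\Delta-\lambda$ on $\HH$ is
\[
 G(p,p')=\theta^s\Phi(\theta),\qquad\theta=\frac{\rho(p)\rho(p')}{\rho(p)\rho(p')+|p-p'|^2},
\]
where $\Phi$ is a constant multiple of ${}_2F_1(s,s-\frac{d-1}2;2s-d+1;\cdot)$. Green's formula gives $\chi v(p)=\int_\HH G(p,p')e(p')\,dp'$. Indeed, $G(p,\cdot)$ and $\chi v$ both lie in $\rho^sC^\infty$ near $S$, so the boundary term at $\rho=\varepsilon$ is $O(\varepsilon^{2\Rea s+1-d})$. The function $\rho(p)^{-s}\rho(p')^{-s}G(p,p')$ is holomorphic and bounded for $p$ in a complex neighborhood of $\xi$, uniformly for $p'$ in the support of $e$. As $\rho^se$ is integrable, the claim follows.
\end{proof}

Let $\tau$ be a nonempty cube. For large $R$, the intersection of the closed $R$-neighborhoods of the $C_h$, $h\in\tau$, is a nonempty convex set with ideal boundary $\Lambda_\tau$. Each of its points is moved into a fixed compact set by some $\gamma\in\Gamma$. By local finiteness of the hulls, these $\gamma$ lie in finitely many cosets of $\Gamma_\tau$. So $\Gamma_\tau$ acts cocompactly on this convex set. Thus $\Gamma_\tau$ is convex cocompact, possibly elementary, with limit set $\Lambda_\tau\ne S$.

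Fix a torsion-free, orientation-preserving normal subgroup $\Gamma'$ of finite index in $\Gamma$. Let $\mc E$ consist of $d/2$ and of those real $s>d/2$ for which $s(d-s)$ is an $L^2$-eigenvalue of $(\Gamma_\tau\cap\Gamma')\backslash\HH$ for some nonempty cube $\tau$. By Lemma~\ref{lem:finite} only finitely many manifolds occur. Each has infinite volume and finitely many eigenvalues \cite{LP}. So $\mc E$ is a finite subset of $[d/2,d)$.

The next proposition is a form of the extension theorem of Bunke and Olbrich \cite{BO00}. We derive it from the following theorem of Mazzeo and Melrose \cite{MM}, see also \cite[Section~3]{GZ}. Let $M$ be a convex cocompact hyperbolic manifold of infinite volume, with conformal compactification $\overline M$ and boundary defining function $\varrho$. Let $e\in C^\infty(\overline M)$ vanish to infinite order at the boundary. Then $\varrho^{-s}(\Delta-s(d-s))^{-1}e$ continues meromorphically in $s$, with values in $C^\infty(\overline M)$, to a neighborhood of $\{\Rea s\ge d/2\}$.

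\begin{prop}\label{prop:scatt}
Let $s\notin\mc E$. Let $G=\Gamma_\tau$ and $\Omega=S\sm\Lambda_\tau$ for a nonempty cube $\tau$, or let $G$ be trivial and $\Omega=S$.
\begin{enumerate}[{\rm(i)}]
\item A $G$-invariant eigenfunction on $\HH$ which is outgoing on $\Omega$ vanishes.
\item Let $(\Omega_i)$ be a finite cover of $\Omega$ by $G$-invariant open subsets. Let $w_i$ be $G$-invariant eigenfunctions on $\HH$ such that $w_i-w_j$ is outgoing on $\Omega_i\cap\Omega_j$. Then there is a unique $G$-invariant eigenfunction $w$ on $\HH$ such that $w-w_i$ is outgoing on $\Omega_i$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat $G\cap\Gamma'$. In (ii), uniqueness follows from (i), and it gives invariance under the full group $G$. Put $M=(G\cap\Gamma')\backslash\HH$.

(i) Let $v\in\varrho^sC^\infty(\overline M)$ be an eigenfunction. If $\Rea s>d/2$, then $v\in L^2(M)$. Since $\Delta$ is self-adjoint and $s\notin\mc E$, we get $v=0$. If $\Rea s=d/2$, then $\lambda$ is real. Green's identity for $v$ and $\bar v$ on $\{\varrho\ge\varepsilon\}$ gives in the limit
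\[
 (s-\bar s)\int_{\partial\overline M}|\varrho^{-s}v|^2=0 .
\]
So the boundary value vanishes, and $v=0$ by Lemma~\ref{lem:germ}.

(ii) Take a smooth partition of unity $(\chi_i)$ on $\overline M$ such that the support of $\chi_i$ meets the boundary only in the image of $\Omega_i$. Put $w'=\sum\chi_iw_i$. Near $\Omega_j$ we have $w'-w_j=\sum\chi_i(w_i-w_j)\in\varrho^sC^\infty$. Hence $(\Delta-\lambda)w'\in\varrho^{s+1}C^\infty(\overline M)$. By \eqref{indicial} and Borel's lemma, we can change $w'$ by an element of $\varrho^sC^\infty(\overline M)$ so that $e=(\Delta-\lambda)w'$ vanishes to infinite order.

The continued resolvent applied to $e$ has no pole at $s$, since its leading Laurent coefficient would be a nonzero eigenfunction in $\varrho^sC^\infty(\overline M)$. So $e=(\Delta-\lambda)w''$ with $w''\in\varrho^sC^\infty(\overline M)$. By Lemma~\ref{lem:germ}(ii), $w=w'-w''$ has the required properties.
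\end{proof}

\section{The isomorphism between period functions and Laplace eigenfunctions}\label{sec:isom}

Throughout this section let $s\notin\mc E$. By Proposition~\ref{prop:fin}, parts (i) and (ii) of Theorem~A are consequences of the following explicit statement.

\begin{thm}\label{thm:main}
Let $f\in\PF_s(\Gamma;\mc W)$. For each state $\alpha$ there is a unique eigenfunction $v(\alpha)$ on $\HH$ which is outgoing on $D_\alpha$ with boundary value $f(\alpha)$. The function
\begin{equation}\label{uf}
 u_f=\sum_{\sigma}(-1)^{|\sigma|-1}v(\sigma x,\sigma),
\end{equation}
where $\sigma$ runs through the nonempty cubes at $x$, does not depend on the vertex $x$. The map $f\mapsto u_f$ gives isomorphisms
\[
 \PF_s(\Gamma;\mc W)\to E_s(\Gamma)\qquad\text{and}\qquad\PF^0_s(\Gamma;\mc W)\to\MCF_s(\Gamma).
\]
\end{thm}

At a vertex $x_q$, all series are understood as $\sum^*$. The proof has three steps. Proposition~\ref{prop:ext} constructs the functions $v(\alpha)$. Proposition~\ref{prop:add} shows that they are additive. Proposition~\ref{prop:surj} constructs the inverse map.

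\begin{prop}\label{prop:ext}
Let $f\in\PF_s(\Gamma;\mc W)$ and let $\alpha=(x,\tau)$ be a state. Then $f(\alpha)$ is the boundary value of a unique eigenfunction $v(\alpha)$ on $\HH$ which is outgoing on $D_\alpha$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:germ} gives, for each state $\beta$, an open set $U_\beta\subset\HB$ with $U_\beta\cap S=D_\beta$ and an outgoing eigenfunction $\tilde v(\beta)$ on $U_\beta$ with boundary value $f(\beta)$. Since stabilizers are finite, we can arrange that $U_{\gamma\beta}=\gamma U_\beta$ and that each component of $U_\beta$ meets $S$. Then $\tilde v(\gamma\beta)=\tilde v(\beta)\circ\gamma^{-1}$.

Let $V$ be a connected open subset of $\HB$ which meets $S$ and is relatively compact in $\HH\cup D_\alpha$. We claim that for $\beta=\alpha$ and for each descendant $\beta$ of $\alpha$ there is an outgoing eigenfunction on $V$ with boundary value $f(\beta)$.

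By Lemma~\ref{lem:contr}(i), $V\subset U_\beta$ for all but finitely many of these $\beta$, and then we take $\tilde v(\beta)$. We treat the remaining $\beta=(x',\tau')$ by descending induction on $|\Sep(x',\tau x)|$. This number is larger for the successors of $\beta$, so their functions are already defined. Add them with the signs from \eqref{TO}. If $x'=x_q$, then $q\notin\overline V$, and all but finitely many terms are $L_q$-translates of the $\tilde v(\sigma x',\sigma)$ with $\sigma\in\Sigma_q$. So Lemma~\ref{lem:sum}(i) applies, and the sum is an outgoing eigenfunction because $t^s$ is one. In both cases the boundary value is $(\mc L_sf)(\beta)=f(\beta)$. This proves the claim.

Now let $V$ exhaust $\HH\cup D_\alpha$ and use the uniqueness in Lemma~\ref{lem:germ}(i).
\end{proof}

For uniform $\Gamma$, this proof writes each value of $u_f$ as a finite sum of series \eqref{series}.

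To prove additivity we also need the analogous equations along intersections of walls. Let $\kappa$ be a possibly empty cube. Consider families $v(x,\tau)$ of eigenfunctions on $\HH$, indexed by all pairs in which $\tau$ is a cube at $x$ containing $\kappa$. If $\kappa=\emptyset$, this includes the pairs $(x,\emptyset)$. Put
\[
 \mc R_\kappa v(x,\tau)=\sum_\sigma(-1)^{|\sigma|}v(\sigma x,\sigma*\tau).
\]
Here $\sigma$ runs through the cubes at $x$, including $\emptyset$, which are disjoint from $\tau$ and for which $\sigma\cup\kappa$ is a cube. The sum is finite if $\kappa\neq\emptyset$. We call $v$ a \emph{$\kappa$-solution} if
\begin{itemize}
\item[(S1)] $v(\gamma x,\gamma\tau)=v(x,\tau)\circ\gamma^{-1}$ for all $\gamma\in\Gamma_\kappa$,
\item[(S2)] $v(x,\tau)$ is outgoing on $D(x,\tau\sm\kappa)$,
\item[(S3)] $\mc R_\kappa v=0$.
\end{itemize}
For $\kappa=\emptyset$, conditions (S1) and (S2) ensure that the regularized sums exist.

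\emph{Taking boundary values identifies the $\emptyset$-solutions with $\PF_s(\Gamma;\mc W)$.} Indeed, the boundary values of an $\emptyset$-solution form a period function. Conversely, the functions from Proposition~\ref{prop:ext} satisfy (S1)--(S3) for $\tau\ne\emptyset$, by the uniqueness in Lemma~\ref{lem:germ}(i). For $\tau=\emptyset$, condition (S3) defines $v(x,\emptyset)$ to be the right-hand side of \eqref{uf}.

For $h\in\tau\sm\kappa$ we define the \emph{defect}
\[
 J_hv(x,\tau)=v(x,\tau\sm\{h\})-v(x,\tau)-v(hx,\tau).
\]
One should think of $v(x,\tau)$ as attached to the region $\bigcap_{k\in\tau}k_x$. Then $J_hv=0$ is additivity under cutting along $h$. The following identity is the reason for the choice of the operator \eqref{TO}.

\begin{lem}\label{lem:defect}
If $v$ satisfies {\rm(S1)} and {\rm(S2)}, then for $h\in\tau\sm\kappa$
\[
 \mc R_\kappa v(x,\tau\sm\{h\})-\mc R_\kappa v(x,\tau)=\mc R_{\kappa\cup\{h\}}(J_hv)(x,\tau).
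\]
\end{lem}

\begin{proof}
Put $\tau_0=\tau\sm\{h\}$, and let $\sigma$ be an index in the sum $\mc R_\kappa v(x,\tau)$. If $\sigma\cup\{h\}$ is not a cube, then $\sigma*\tau_0=\sigma*\tau$, and the two terms with index $\sigma$ cancel. This accounts for all but finitely many terms.

The other $\sigma$ are exactly the indices of the sum on the right. For them we have $\sigma*\tau_0=(\sigma*\tau)\sm\{h\}$ and $(\sigma\cup\{h\})*\tau_0=\sigma*\tau$. Moreover, the cubes $\sigma\cup\{h\}$ are precisely the indices which occur for $\tau_0$ but not for $\tau$. So each such $\sigma$ contributes
\[
 (-1)^{|\sigma|}\big(v(\sigma x,(\sigma*\tau)\sm\{h\})-v(\sigma x,\sigma*\tau)-v(h\sigma x,\sigma*\tau)\big)
\]
to the left-hand side. This equals $(-1)^{|\sigma|}J_hv(\sigma x,\sigma*\tau)$.
\end{proof}

\begin{prop}\label{prop:add}
Let $v$ be a $\kappa$-solution.
\begin{enumerate}[{\rm(i)}]
\item All defects $J_hv$ vanish, and $v(x,\tau)$ depends only on the set $\{h_x\mid h\in\tau\}$.
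\item If $\kappa\ne\emptyset$, or if $\kappa=\emptyset$ and $v(x,\emptyset)=0$, then $v=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Cubes have bounded size by Lemma~\ref{lem:finite}, so we may use descending induction on $|\kappa|$.

(i) Let $h\notin\kappa$ be such that $\kappa\cup\{h\}$ is a cube. The family $J_hv$ satisfies (S1) for $\kappa\cup\{h\}$. It satisfies (S2), since each of its three terms is outgoing on $D(x,\tau\sm(\kappa\cup\{h\}))$. It satisfies (S3) by Lemma~\ref{lem:defect}. So $J_hv=0$ by the induction hypothesis (ii).

Comparing $J_hv(x,\tau)=0$ with $J_hv(hx,\tau)=0$ gives $v(x,\tau\sm\{h\})=v(hx,\tau\sm\{h\})$. The second claim now follows from Lemma~\ref{lem:comb}(iv). With (S1), it shows that $v(x,\tau)$ is $\Gamma_\tau$-invariant.

(ii) We first show that $v(x,\tau)$ is outgoing on $S\sm\Lambda_\kappa$. This is void for $\kappa=\emptyset$. Otherwise let $\zeta\in S\sm\Lambda_\kappa$. Applying (S3) $N$ times writes $v(x,\tau)$ as a finite signed sum of functions $v(x',\tau')$, where $(x',\tau')$ is a descendant of generation $N$ with $\kappa\subset\tau'$. By Lemma~\ref{lem:contr}(ii), \eqref{desc} and (S2), all these functions are outgoing near $\zeta$ if $N$ is large.

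Next we show $v(x,\tau)=0$ by ascending induction on $|\tau|$. For $\tau=\emptyset$ this is the hypothesis. Let $\tau\ne\emptyset$. For each $h\in\tau\sm\kappa$, part (i) and the induction hypothesis give $v(x,\tau)=-v(hx,\tau)$. By (S2), this function is outgoing on both sides of $h$. Together with the previous paragraph, $v(x,\tau)$ is outgoing on $S\sm\Lambda_\tau$. It is $\Gamma_\tau$-invariant, so it vanishes by Proposition~\ref{prop:scatt}(i).
\end{proof}

\begin{prop}\label{prop:surj}
For each $u\in E_s(\Gamma)$ there is an $\emptyset$-solution $v$ with $v(x,\emptyset)=u$ for all $x$.
\end{prop}

\begin{proof}
Let $O$ run through the sets consisting of one side of each wall in some cube $\tau$. By induction on $|O|$ we construct $\Gamma_\tau$-invariant eigenfunctions $v_O$ on $\HH$, starting with $v_\emptyset=u$, such that for all $H\in O$
\begin{equation}\label{local}
 \text{$v_O$ is outgoing on $H^*$}\qquad\text{and}\qquad\text{$v_O-v_{O\sm\{H\}}$ is outgoing on $H$.}
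\end{equation}
The sets $H$ and $H^*$ with $H\in O$ form a $\Gamma_\tau$-invariant cover of $S\sm\Lambda_\tau$. We attach $v_{O\sm\{H\}}$ to $H$ and $0$ to $H^*$. Let $H,K\in O$ be distinct. By the induction hypothesis, $v_{O\sm\{H\}}$ is outgoing on $H\cap K^*$. On $H\cap K$, both $v_{O\sm\{H\}}$ and $v_{O\sm\{K\}}$ differ from $v_{O\sm\{H,K\}}$ by outgoing functions. So Proposition~\ref{prop:scatt}(ii) gives a unique $v_O$. Uniqueness implies $v_{\gamma O}=v_O\circ\gamma^{-1}$ for all $\gamma\in\Gamma$.

We claim that for $O=O_0\sqcup\{H\}$ the function
\[
 v_{O_0}-v_{O_0\cup\{H\}}-v_{O_0\cup\{H^*\}}
\]
vanishes. It is $\Gamma_\tau$-invariant. By \eqref{local} it is outgoing on $H$, on $H^*$, and on $K^*$ for $K\in O_0$. On $K\in O_0$ it differs by an outgoing function from the same expression for $O_0\sm\{K\}$, which is zero by induction. So it is outgoing on $S\sm\Lambda_\tau$, and Proposition~\ref{prop:scatt}(i) proves the claim.

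Put $v(x,\tau)=v_O$ with $O=\{h_x\mid h\in\tau\}$. Then (S1) and (S2) hold, and all defects vanish. By Lemma~\ref{lem:defect}, the eigenfunction $r_x=\mc R_\emptyset v(x,\tau)$ does not depend on $\tau$. It remains to show $r_x=0$. Taking $\tau=\{h\}$ and using Lemmas~\ref{lem:comb}(iii) and \ref{lem:sum}(i), we see that $r_x$ is outgoing on $h^x$ for every $h$ adjacent to $x$.

If $x$ is not of the form $x_q$, then $r_x$ is outgoing on $S$ by Lemma~\ref{lem:cover}. It vanishes by Proposition~\ref{prop:scatt}(i) for the trivial group.

Let $x=x_q$. Then $r_x$ is $L_q$-periodic and outgoing on $\R^d$. Its Fourier coefficient of frequency $\nu$ is therefore a multiple of $t^{d/2}I_{s-d/2}(2\pi|\nu|t)$ if $\nu\ne0$, and a multiple of $t^s$ if $\nu=0$. Taking $\tau=\emptyset$ and using $a_q=0$ and Lemma~\ref{lem:sum}(ii), we find
\[
 r_x=bt^{d-s}+O(t^{d-\Rea s-1})\qquad(t\to\infty)
\]
for some constant $b$. The Bessel functions grow exponentially, and $t^s$ does not have this asymptotic form, because $\Rea s\ge d/2$ and $s\ne d/2$. So all Fourier coefficients vanish.
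\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\in\PF_s(\Gamma;\mc W)$, and let $v$ be the corresponding $\emptyset$-solution. By Proposition~\ref{prop:add}(i), $u_f=v(x,\emptyset)$ does not depend on $x$. By (S1) it is $\Gamma$-invariant. Evaluating \eqref{uf} at $x=x_q$ with Lemma~\ref{lem:sum}(ii) and \eqref{phiq} gives
\[
 u_f(z,t)=c_q(f)B_q\,t^{d-s}+O(t^{d-\Rea s-1}).
\]
Thus $u_f$ has polynomial growth, $a_q=0$ and $b_q=c_q(f)B_q$. So $u_f\in E_s(\Gamma)$, and $u_f$ is a cusp form if and only if $f\in\PF_s^0(\Gamma;\mc W)$. The linear map $f\mapsto u_f$ is injective by Proposition~\ref{prop:add}(ii) and surjective by Proposition~\ref{prop:surj}.
\end{proof}

\section{Dependence on the choice of walls}\label{sec:choices}

The operator $\mc L_s$ depends on $\mc W$. The individual components of a period function do not, in the following sense.

\begin{prop}
Let $\mc W$ and $\widetilde{\mc W}$ be two choices, and let $s$ lie outside both exceptional sets. Let $f$ and $\tilde f$ be the period functions of the same $u\in E_s(\Gamma)$. If a state $(x,\tau)$ for $\mc W$ and a state $(\tilde x,\tau)$ for $\widetilde{\mc W}$ choose the same sides of the walls in $\tau$, then $f(x,\tau)=\tilde f(\tilde x,\tau)$.
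\end{prop}

\begin{proof}
Both are the boundary value of $v_O$. This function is determined by $u$, by $\Gamma_\tau$-invariance and by \eqref{local}, and none of these involves a wall outside $\tau$.
\end{proof}

The choice of $\mc W$ does affect the exceptional set. The next statement completes the proof of Theorem~A.

\begin{prop}
Let $d=2$. If all walls are round, then $\mc E=\{1\}$. For every lattice and every $\varepsilon>0$, one can choose $\mc W$ such that $\mc E\subset[1,1+\varepsilon]$. For small $\varepsilon$, no eigenvalue of $\Gamma$ other than $1$ then has its parameter in $\mc E$.
\end{prop}

\begin{proof}
Consider a convex cocompact group whose limit set has Hausdorff dimension $\delta$. The bottom of its spectrum is $\delta(2-\delta)$ if $\delta>1$, and it is $1$ otherwise \cite{Sullivan}. So each $s\in\mc E\sm\{1\}$ is at most the dimension of some wall. This proves the first claim, which applies to Bianchi groups by Example~\ref{ex:W}(c).

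In general, Example~\ref{ex:W}(b) allows us to use only $K$-quasicircles with $K=1+\varepsilon$. These have dimension at most $K$, because $K$-quasiconformal maps are H\"older continuous with exponent $1/K$. The last claim holds since $\Gamma$ has only finitely many eigenvalues in $[0,1)$.
\end{proof}

\begin{remark}\label{rem:final}
Our method does not apply at $s=d/2$. For a round wall $h$ and $d=2$, the function $1/\cosh\dist(\cdot,C_h)$ is an eigenfunction with $s=1$. It is invariant under the stabilizer of $h$ and outgoing on $S\sm h$. So Proposition~\ref{prop:scatt}(i) fails at this point.

For $d=1$, the period functions defined here differ from those of \cite{LZ,Pohl}. There the circle is cut at cuspidal points, whereas our walls consist of fixed points of hyperbolic elements. The cusps enter only through the vertices $x_q$ and the equations \eqref{fin2}.
\end{remark}

\begin{thebibliography}{99}

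\bibitem{BW} N.~Bergeron and D.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012).

\bibitem{Br} R.~Bruggeman, \emph{Automorphic forms, hyperfunction cohomology, and period functions}, J. Reine Angew. Math. \textbf{492} (1997).

\bibitem{BCMP} R.~Bruggeman, Y.~Choie, R.~Miatello, and A.~Pohl, \emph{Cusp forms and parabolic cohomology classes for symmetric spaces of rank one}, arXiv:2605.02599.

\bibitem{BCP} R.~Bruggeman, Y.~Choie, and A.~Pohl, \emph{Period functions for vector-valued Maass cusp forms of real weight, with an application to Jacobi Maass cusp forms}, arXiv:2408.03104.

\bibitem{BLZ} R.~Bruggeman, J.~Lewis, and D.~Zagier, \emph{Period functions for Maass wave forms and cohomology}, Mem. Amer. Math. Soc. \textbf{237} (2015).

\bibitem{BP} R.~Bruggeman and A.~Pohl, \emph{Eigenfunctions of transfer operators and automorphic forms for Hecke triangle groups of infinite covolume}, Mem. Amer. Math. Soc. \textbf{287} (2023).

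\bibitem{BO95} U.~Bunke and M.~Olbrich, \emph{Gamma-cohomology and the Selberg zeta function}, J. Reine Angew. Math. \textbf{467} (1995).

\bibitem{BO00} U.~Bunke and M.~Olbrich, \emph{The spectrum of Kleinian manifolds}, J. Funct. Anal. \textbf{172} (2000).

\bibitem{CaF} P.~Cartier and D.~Foata, \emph{Probl\`emes combinatoires de commutation et r\'earrangements}, Lecture Notes in Math. 85, Springer, 1969.

\bibitem{CM} C.-H.~Chang and D.~Mayer, \emph{The transfer operator approach to Selberg's zeta function and modular and Maass wave forms for $\PSL(2,\Z)$}, Emerging applications of number theory, IMA Vol. Math. Appl. 109, Springer, 1999.

\bibitem{CF} D.~Cooper and D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic $3$-manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem{DFG} S.~Dyatlov, F.~Faure, and C.~Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE \textbf{8} (2015).

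\bibitem{EG} E.~Einstein and D.~Groves, \emph{Relative cubulations and groups with a $2$-sphere boundary}, Compos. Math. \textbf{156} (2020).

\bibitem{Fried} D.~Fried, \emph{The zeta functions of Ruelle and Selberg. I}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986).

\bibitem{GZ} C.~R.~Graham and M.~Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. \textbf{152} (2003).

\bibitem{Hilgert} J.~Hilgert, \emph{Quantum-classical correspondences for locally symmetric spaces}, arXiv:2303.00578.

\bibitem{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. (2) \textbf{175} (2012).

\bibitem{KW} J.~Kahn and A.~Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. \textbf{170} (2021).

\bibitem{LP} P.~Lax and R.~Phillips, \emph{The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces}, J. Funct. Anal. \textbf{46} (1982).

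\bibitem{LZ} J.~Lewis and D.~Zagier, \emph{Period functions for Maass wave forms. I}, Ann. of Math. (2) \textbf{153} (2001).

\bibitem{LT} A.~Lopes and P.~Thieullen, \emph{Eigenfunctions of the Laplacian and associated Ruelle operator}, Nonlinearity \textbf{21} (2008).

\bibitem{Manin} Yu.~Manin, \emph{Remarks on modular symbols for Maass wave forms}, Algebra Number Theory \textbf{4} (2010).

\bibitem{Mayer} D.~Mayer, \emph{The thermodynamic formalism approach to Selberg's zeta function for $\PSL(2,\Z)$}, Bull. Amer. Math. Soc. (N.S.) \textbf{25} (1991).

\bibitem{MM} R.~Mazzeo and R.~Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. \textbf{75} (1987).

\bibitem{MP} M.~M\"oller and A.~Pohl, \emph{Period functions for Hecke triangle groups, and the Selberg zeta function as a Fredholm determinant}, Ergodic Theory Dynam. Systems \textbf{33} (2013).

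\bibitem{Pohl} A.~Pohl, \emph{A dynamical approach to Maass cusp forms}, J. Mod. Dyn. \textbf{6} (2012), arXiv:1208.6178.

\bibitem{Poll91} M.~Pollicott, \emph{Some applications of thermodynamic formalism to manifolds with constant negative curvature}, Adv. Math. \textbf{85} (1991).

\bibitem{Poll94} M.~Pollicott, \emph{The Picard group, closed geodesics and zeta functions}, Trans. Amer. Math. Soc. \textbf{344} (1994).

\bibitem{Sageev} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. (3) \textbf{71} (1995).

\bibitem{Sullivan} D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987).

\end{thebibliography}

\end{document}
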